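\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\EE}{\mathcal E}
\newcommand{\WW}{\mathcal W}
\newcommand{\hh}{\mathfrak h}
\newcommand{\Hf}{H_{\rm f}}
\newcommand{\Hr}{H_{\rm r}}
\newcommand{\Ob}{\Omega_{\rm b}}
\newcommand{\Oi}{\Omega_{\rm ion}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\LIM}{LIM}
\DeclareMathOperator*{\slim}{s-lim}

\begin{document}
\title{Asymptotic completeness through the ionization threshold for an atom coupled to a massless field in the dipole approximation}
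\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove asymptotic completeness for a quantum particle which moves in a potential with an attractive Coulomb tail and is coupled to a massless Bose field in the dipole approximation. The main example is the hydrogen atom in the model of Pauli and Fierz. There is no infrared cut-off and no restriction on the energy or on the strength of the coupling. Every state is the sum of a state which relaxes to the ground state, emitting finitely many bosons, and a state in which the particle escapes with non-zero velocity, accompanied by the infinite Bloch--Nordsieck cloud. In particular the scattering matrix is unitary. The main step is to show that soft radiation cannot bring the particle to rest at the ionization threshold.
\end{abstract}

\section{Introduction}

In the dipole approximation, a particle of mass $m$ which moves in a potential $V$ and interacts with a massless Bose field has the Hamiltonian
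\begin{equation}\label{dip}
H_{\rm dip}=\frac1{2m}(p-A)^2+V(q)+\Hf,\qquad
A=\sum_\alpha\int_{\R^3}\frac{\hat\varrho(k)}{\sqrt{2|k|}}\,e_\alpha(k)\big(a_\alpha(k)+a_\alpha^*(k)\big)dk .
\end{equation}
Here $q,p$ are the position and momentum of the particle, $\Hf$ is the energy of the field with dispersion relation $\omega=|k|$, and $\varrho$ is the charge distribution, which provides an ultraviolet cut-off. With two transverse polarization vectors $e_\alpha(k)$ this is the model in which Pauli and Fierz \cite{PF} studied the infrared catastrophe. With the single vector $e(k)=k/|k|$ it is the dipole form of Nelson's massless model, after the static field of the particle has been removed by the usual formal dressing transformation. We treat both cases. The potential behaves like $-Z/|q|$ at infinity, $Z>0$, so that the particle can be bound and can also be ionized.

L\H{o}rinczi, Minlos and Spohn \cite{LMS} showed that for a confined particle the static field already drives the ground state of Nelson's model out of Fock space. One change of representation repairs this \cite{LMS,Ar3}. If the particle can escape, the cloud of soft bosons depends on its final velocity, which is itself an outcome of the dynamics. The infrared problem then becomes a question about long times: what does the particle do, and which representations of the canonical commutation relations (CCR) does the outgoing radiation carry? Since Bloch and Nordsieck \cite{BN} the expected answer has been that there are two possibilities. Either the atom relaxes to its ground state and finitely many bosons are emitted, or the particle leaves with some velocity $v\ne0$ and the radiation is in a non-Fock coherent representation determined by $v$. Asymptotic completeness is the statement that nothing else happens.

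Energy conservation allows much else. A finite energy can be spent on infinitely many bosons. In particular the particle could lose ever smaller amounts of energy and approach the ionization threshold from above, without ever being bound and without retaining any velocity. In Schr\"odinger scattering theory a threshold is avoided by a cut-off in the total energy. Here the radiation can carry any amount of energy, so the threshold is met at every total energy above it.

Completeness has so far been proved in situations where the threshold plays no role. For a bound particle it is known for massive bosons \cite{DG2} and with an infrared cut-off \cite{FGS1}. Without a cut-off it is known for (\ref{dip}) with harmonic $V$ \cite{Ar2} and small perturbations of it \cite{Sp}, and for the weakly coupled spin-boson model \cite{DGK,FaS}. For atoms below the threshold, Faupin and Sigal \cite{FaS} prove it at small coupling assuming a uniform bound on the boson number; see also G\'erard \cite{Ge}. For a free particle it is known at small coupling with an infrared cut-off \cite{FGS2}, and without the cut-off scattering states were constructed in \cite{Pi,CFP}. M{\o}ller operators for potential scattering in the dipole approximation were constructed by Blanchard \cite{Bl} and Arai \cite{Ar1}. The photoelectric effect has been derived to leading order in the coupling \cite{BKZ,GZ}. Radiation from classical Coulomb orbits, without back reaction, is analysed in \cite{MS,Go}.

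We prove the expected alternative for (\ref{dip}) at all energies and all couplings (Theorem \ref{main}). The treatment of the threshold rests on a comparison of scales. A particle of energy close to zero spends a time of order $\Lambda^{3/2}$ at distance $\Lambda$ from the nucleus. By Huygens' principle the radiation emitted earlier, however many bosons it contains, does not act on it, and the vacuum fluctuations displace it only by $(\log\Lambda)^{1/2}$. Thus it follows the Kepler dynamics. If it turns back, its energy is of order $-1/\Lambda$. The energy of the radiation which has left can be separated from the rest with an error of order $\Lambda^{-3/2}$, which is much smaller. We deduce that a particle which turns back ends up bound. We may therefore absorb it at the turning point, and for the resulting dissipative Kepler dynamics the threshold is easily excluded.

The division into incoming and outgoing states follows Enss \cite{En}. The use of Huygens' principle in the scattering of massless bosons goes back to Buchholz \cite{Bu}. We also use the extension to negative frequencies of \cite{JP,Ge}, a phase space calculus adapted to zero energy as in \cite{FoS}, the sum of squares behind the quantum energy inequalities \cite{Fl,FE}, and an argument on retarded commutators of the kind introduced in \cite{JL}.

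The paper is arranged as follows. Section 2 treats the particle without potential and contains the estimate based on Huygens' principle. In Section 3 we define the wave operators, state the main theorem and reduce it to three statements. Section 4 proves completeness below the threshold. Section 5 shows that a state orthogonal to all scattering states must stay near the nucleus. Section 6 shows that a state which stays near the nucleus radiates all its energy above that of the ground state.

The dipole approximation is essential for Section 5, where we use that the momentum of a distant particle is not changed by the field. We do not prove the corresponding theorem with boson recoil.

\section{The free particle and its field}

\subsection{Normal modes}

Throughout we assume the following.
\begin{itemize}
\item[(C)] $\varrho$ is a real, radial Schwartz function and $\hat\varrho$ has no zeros.
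\item[(P)] $V$ is real and $\langle q\rangle^2\,(V(q)+Z/|q|)\in L^2(\R^3)+L^\infty(\R^3)$ for some $Z>0$.
\end{itemize}
Condition (C) holds for a Gaussian of any width and any non-zero total charge $e$. Condition (P) covers the hydrogen atom, any finite number of fixed nuclei, and the usual model potentials for a valence electron.

The three components of the polarization vectors are orthogonal and have equal norms on every sphere $|k|=\omega$. Hence only three radial modes are coupled. The others form a free tensor factor, which we drop. We are left with
\[
\hh=L^2(\R_+,d\omega)\otimes\mathbb C^3,\qquad \HH=L^2(\R^3)\otimes\FF,\qquad\FF=\FF(\hh).
\]
The Fock vacuum is $\Omega_0$, the number operator is $N$, and $W(f)=e^{i(a(f)+a^*(f))}$. For a scalar function $f$ let $\Phi(f)$ be the vector with components $a_j(f)+a_j^*(f)$. Then $A=\Phi(\lambda)$ with $\lambda(\omega)=c_0\,\omega^{1/2}\hat\varrho(\omega)$, where $c_0^2=4\pi/3$ for the Maxwell field and $c_0^2=2\pi/3$ for the scalar field. The operator $H_{\rm dip}$ is self-adjoint and bounded below on $D(p^2)\cap D(\Hf)$, see \cite{HS}.

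We use the known diagonalization of the $A^2$ term \cite{Ar1,HS}, in the form given in \cite{MSU}. The operator $\Hf+A^2/2m$ is self-adjoint on $D(\Hf)$. There are a constant $E_*$ and a unitary Bogoliubov transformation $\mathcal V$ which takes it to $d\Gamma(S)+E_*$ and takes $A$ to $\Phi(S^{-1/2}\omega^{1/2}\lambda)$, where
$S^2=\omega^2+\frac2m|\omega^{1/2}\lambda\rangle\langle\omega^{1/2}\lambda|$. Put
\[
\Delta(\omega)=m+c_0^2\int_\R\frac{\nu\,\hat\varrho(\nu)^2}{\nu-\omega-i0}\,d\nu,\qquad M=\Delta(0),\qquad \gamma=\frac{c_0|\hat\varrho|}{|\Delta|}.
\]
By (C), $|\Delta|$ is even, smooth and bounded away from zero, with bounded derivatives. Thus \emph{$\gamma$ is an even Schwartz function without zeros.} By the formula for rank one perturbations, $S$ is absolutely continuous and $\omega^{1/2}\lambda$ is a cyclic vector with spectral density $m^2\omega\lambda^2/|\Delta|^2$. The same formula at zero gives $1/m-2\int_0^\infty\gamma^2d\omega=1/M$. In the spectral representation of $S$, the operator $H_{\rm dip}-E_*$ becomes
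\begin{equation}\label{H}
H=H_0+V(q),\qquad H_0=\frac{p^2}{2m}+\Hf-p\cdot\phi,\qquad\phi=\Phi(g),\quad g=\omega^{1/2}\gamma .
\end{equation}
Completing the square,
\begin{equation}\label{b}
H_0=\frac{p^2}{2M}+\Hr,\qquad \Hr=\int_0^\infty\omega\,b^*(\omega)\cdot b(\omega)\,d\omega,\qquad b(\omega)=a(\omega)-\frac{g(\omega)}\omega\,p .
\end{equation}
So $M$ is the renormalized mass and the ionization threshold is $0$. The infrared divergence is the fact that $g/\omega\notin L^2$. Trial states $u\otimes\Omega_0$ with widely spread $u$ show that $E_0=\inf\operatorname{Spec}H<0$.

By a dilation of $q$ we arrange that $M=1$. We write
\[
\psi_t=e^{-itH}\psi,\qquad X(t)=e^{itH}Xe^{-itH},\qquad f_t=e^{-it\omega}f
\]
for vectors, operators and one-boson functions. The form domain of $H$ is $\QQ$, with norm $\|\cdot\|_\QQ$. Operators on $L^2(\R^3)$ are called particle operators. Let $\hh_0=C_c^\infty((0,\infty))\otimes\mathbb C^3$, and let $\mathcal D_0$ be the span of the vectors $u\otimes a^*(f_1)\cdots a^*(f_n)\Omega_0$ with $u$ Schwartz and $f_i\in\hh_0$.

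Twice we need a reduction to finitely many modes. Let $P_n$ be the projection in $\hh$ onto the functions which vanish outside $[2^{-n},2^n]$ and are constant on dyadic intervals of length $4^{-n}$. The finite rank operators $\omega^{1/2}P_n\omega^{-1/2}$ and their adjoints tend strongly to $1$.

\subsection{Fluctuations of the position}

Let $U_\tau=e^{-i\tau\Hr}$ and
\[
\theta_\tau=\int_0^\tau e^{is\Hf}\phi\,e^{-is\Hf}ds,\qquad G(s)=2\int_0^\infty\gamma^2\cos(\omega s)\,d\omega,\qquad c(\tau)=\int_0^\tau G(s)\,ds .
\]
The components of $\theta_\tau$ commute with each other and with all particle operators. Since $\gamma$ is even, $G$ is a Schwartz function. This is the form which Huygens' principle takes here. As the coupling is linear and $p$ commutes with $\Hr$,
\begin{equation}\label{U}
U_\tau=e^{-i\tau\Hf}\,e^{ip\cdot\theta_\tau}\,e^{-ic(\tau)p^2/2},\qquad
i[-p\cdot\phi,\theta_\tau]=(G(0)-G(\tau))\,p .
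\end{equation}
Thus $-\theta_\tau$ is the displacement of the particle by the field present at time zero.

\begin{lemma}\label{noise}
For $\psi\in\mathcal D_0$ we have $\|\langle\theta_\tau\rangle^2\psi_t\|\le C_\psi\log(2+\tau)$ for all $t,\tau\ge0$.
\end{lemma}

\begin{proof}
Fix a component and put $\Theta_s=\theta_{t-s+\tau}-\theta_{t-s}$ for $0\le s\le t$. Since $\Theta_s^2$ is $\Hf$-bounded, $x=\sup_s\|\Theta_s^2\psi_s\|$ is finite. By (\ref{U}), weakly on $D(H)$,
\[
\frac d{ds}\,e^{isH}\Theta_s^2\psi_s=2\big(G(t-s)-G(t-s+\tau)\big)e^{isH}p\,\Theta_s\psi_s .
\]
Also $\|p\,\Theta_s\psi_s\|^2\le\|p^2\psi_s\|\,\|\Theta_s^2\psi_s\|$. Since $G$ is integrable, $x\le\|\Theta_0^2\psi\|+C\sqrt x$. The test function of $\Theta_0$ has squared norm $\int\gamma^2|e^{i\omega\tau}-1|^2d\omega/\omega\le C\log(2+\tau)$, and $\psi\in D(N)$.
\end{proof}

We compare $H$ with the smooth Kepler Hamiltonian
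\begin{equation}\label{h}
h=\tfrac12p^2+V_0,\qquad V_0=-Z/r,\qquad r=(R_0^2+q^2)^{1/2}.
\end{equation}
The large constant $R_0$ is fixed in Lemma \ref{prop}. By (P), $r^2(V-V_0)\in L^2+L^\infty$. From now on $\kappa=\kappa(p)$ denotes a function in $C_c^\infty(\R^3)$ with $0\le\kappa\le1$.

\begin{lemma}\label{cook}
Uniformly in $\tau\ge0$,
\[
\|(VU_\tau\kappa-U_\tau\kappa V_0)\chi\|+\|r^{-2}U_\tau\kappa\chi\|\le C_\kappa\|\langle\theta_\tau\rangle^2r^{-2}\chi\| .
\]
\end{lemma}

\begin{proof}
Drop the factor $e^{-i\tau\Hf}$ in (\ref{U}) and diagonalize $\theta_\tau$. Then $U_\tau\kappa$ has the kernel $k_\tau(q-q'+\theta)$, where $k_\tau$ is bounded in Schwartz space because $c(\tau)$ is bounded. We have
\[
|V_0(q)-V_0(q')|+r(q)^{-2}\le C\langle q-q'\rangle^2\,r(q')^{-2}.
\]
So the kernels of $[V_0,U_\tau\kappa]r^2$ and $r^{-2}U_\tau\kappa r^2$ are at most $C\langle\theta\rangle^2\langle q-q'+\theta\rangle^{-4}$. Such a kernel maps $L^2$ to $L^2\cap L^\infty$, which also accounts for $V-V_0$.
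\end{proof}

\section{Wave operators for the interacting system}

We consider $t\to+\infty$ and usually omit the superscript $+$ on wave operators. Negative times are covered by the time reversal symmetry, which is complex conjugation combined with $(-1)^N$.

We recall the standard construction of asymptotic fields, see \cite{DG2,Ge}. For $f\in\hh_0$ the vector $(f_t,g)\in\mathbb C^3$ decays rapidly in $t$. Hence on $\QQ$
\begin{equation}\label{apm}
a^\pm(f)=\lim_{t\to\pm\infty}e^{itH}a(f_t)e^{-itH}=a(f)+i\int_0^{\pm\infty}(f_u,g)\cdot p(u)\,du .
\end{equation}
The strong limits $W^\pm(f)$ of $e^{itH}W(f_t)e^{-itH}$ exist for the same reason. They form regular representations of the CCR, and $e^{-itH}W^\pm(f)e^{itH}=W^\pm(f_t)$. Eigenvectors of $H$ are annihilated by $a^\pm(f)$, because $f_t\to0$ weakly.

\begin{lemma}\label{energy}
Let $\mathcal L$ be a closed subspace invariant under all $e^{itH}$ and $W^+(f)$, on which $H\ge E$. Then for $\chi\in\mathcal L\cap\QQ$
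\[
\Hf^+(\chi,\chi):=\int_0^\infty\omega\,\|a^+(\omega)\chi\|^2d\omega\le(\chi,(H-E)\chi).
\]
\end{lemma}

\begin{proof}
Consider only $f$ supported in $(\eps,\infty)$. Then $a^+(f)$ lowers the energy by at least $\eps$. So every non-zero invariant subspace contains vacua for these modes, namely the vectors within $\eps/2$ of the bottom of its spectrum. Therefore $\mathcal L$ is the tensor product of the space of vacua and the Fock space of these modes, and $H$ is the sum of its restriction to the vacua and their free energy. Let $\eps\to0$.
\end{proof}

Let $\HH_{\rm pp}$ be the closed span of the eigenvectors of $H$. The wave operators of the bound and of the ionized channel are
\begin{align}
\Ob&:\HH_{\rm pp}\otimes\FF\to\HH,& \Ob(\Psi\otimes W(f)\Omega_0)&=W^+(f)\Psi,\\
\Oi&:\HH\to\HH,& \Oi&=\slim_{t\to\infty}e^{itH}e^{-itH_0}e^{iZ|p|^{-1}\log t}.
\end{align}
The last factor is Dollard's Coulomb phase.

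\begin{lemma}\label{exist}
$\Ob$ and $\Oi$ are well defined isometries with orthogonal ranges. Both ranges are invariant under $e^{itH}$ and $W^+(f)$, and
\begin{equation}\label{inter}
H\Oi=\Oi H_0,\qquad a^+(f)\,\Oi=\Oi\,b(f).
\end{equation}
For $\chi\in\Ran1(h>0)$ the limit of $e^{itH}U_t\kappa e^{-ith}\chi$ exists and lies in $\Ran\Oi$.
\end{lemma}

\begin{proof}
The statements on $\Ob$ hold because eigenvectors are vacua. We use three standard facts about $h$, see \cite{DG1,JMP}. The strong limit of $e^{ith}e^{-itp^2/2}e^{iZ|p|^{-1}\log t}$ exists and has range $\Ran1(h>0)$. For $u$ in a dense subset of this range, $\|r^{-2}e^{-ith}u\|=O(t^{-3/2})$. Finally, for later use, $r^{-s}$ with $s>1/2$ is $h$-smooth on compact subsets of $(0,\infty)$.

Take $\chi=u\otimes\chi'$ with such a $u$ and $\chi'\in D(N)\cap D(\Hf)$. By Lemma \ref{cook} the derivative of $e^{itH}U_t\kappa e^{-ith}\chi$ is $O(t^{-3/2}\log t)$, so the limit exists. As $\kappa\to1$, $(1-\kappa)e^{-ith}\chi\to0$ uniformly in $t$. With the first fact this gives the existence of $\Oi$ and the last claim, since $\kappa$ commutes with the Dollard dynamics. The relations (\ref{inter}) and the invariance follow because the asymptotic field of $H_0$ is $b$. Orthogonality holds because the particle leaves every bounded set for vectors in $\Ran\Oi$, by Lemma \ref{cook}, whereas its distribution in $W(f_t)\Psi$ does not depend on $t$.
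\end{proof}

\begin{theorem}\label{main}
Assume {\rm(C)} and {\rm(P)}. Then $E_0$ is an eigenvalue of $H$, it is the only one, and
\[
\HH=\Ran\Ob^\pm\oplus\Ran\Oi^\pm .
\]
Thus $\Omega^\pm=\Ob^\pm\oplus\Oi^\pm$ are unitary, they transform $(E_0+\Hf)\oplus H_0$ into $H$, and the scattering matrix $(\Omega^+)^*\Omega^-$ is unitary.
\end{theorem}

\begin{corollary}
Let $N_\eps$ be the number of outgoing bosons of energy larger than $\eps$. On $\Ran\Ob$ the outgoing field is a multiple of the Fock representation and $N_\eps$ has a finite limit as $\eps\to0$. On $\Ran\Oi$ it is a direct integral of non-Fock coherent representations, labelled by the final velocity $v=\Oi(p/M)\Oi^*$, and
\[
N_\eps/\log(1/\eps)\longrightarrow c_0^2\,\hat\varrho(0)^2\,v^2>0
\]
in the strong resolvent sense.
\end{corollary}

This follows from (\ref{inter}) and (\ref{b}): on $\mathcal D_0$ we have $\int_\eps^\infty b^*\cdot b\,d\omega=p^2\int_\eps^\infty\gamma^2d\omega/\omega+O(|\log\eps|^{1/2})$. For the Maxwell field the limit is the Bloch--Nordsieck value $e^2v^2/6\pi^2$.

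\begin{definition}
A vector $\xi$ is called {\rm localized} if
\[
\lim_{R\to\infty}\limsup_{T\to\infty}\frac1T\int_0^T\|1(|q|>R)\,\xi_t\|^2dt=0 .
\]
\end{definition}

Let $\KK$ be the orthogonal complement of $\Ran\Ob\oplus\Ran\Oi$ and $\Pi$ the projection onto $\KK$. We fix a limit $\LIM_t$ of the averages $T^{-1}\int_0^Tdt$ along an ultrafilter, $T\to\infty$. It is translation invariant.

\begin{proof}[Proof of Theorem \ref{main}]
We use the theorems of the next three sections. By Theorem \ref{below}, $H\ge0$ on $\KK$. Hence Lemma \ref{energy} gives
\begin{equation}\label{HK}
H\ge\Hf^+\quad\text{on }\KK .
\end{equation}
Suppose that $\KK\neq0$, and take a unit vector $\xi\in\KK$ of bounded energy. It is localized by Theorem \ref{far}. Then Theorem \ref{relax} gives $(\xi,H\xi)-\Hf^+(\xi,\xi)\le E_0<0$, contradicting (\ref{HK}). An eigenvector is localized and has $\Hf^+=0$, so its eigenvalue is $E_0$ by Theorem \ref{relax}. Finally $\HH_{\rm pp}\ne0$ by Theorem \ref{below}, since $E_0<0$.
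\end{proof}

\section{The infrared convergent channel: $H<0$}

\begin{theorem}\label{below}
$\Ran1(H<0)\subset\Ran\Ob$.
\end{theorem}

We do not try to bound the total number of bosons. We trace out those which have left and show that the rest converges in the mean to a mixture of eigenstates.

In this section we return to the original modes and use the gauge in which the field couples to $q$:
\[
H'=e^{-iq\cdot A}H_{\rm dip}\,e^{iq\cdot A}-E_*=K+\Hf+q\cdot\Phi(v),\qquad v=i\omega\lambda,
\]
where $K=p^2/2m+V+q^2\int\omega\lambda^2d\omega-E_*$. Subscripts $t$ on vectors now refer to $H'$. The unitary $\mathcal U=\mathcal Ve^{iq\cdot A}$ takes $H'$ to $H$. If $H'\Psi=E\Psi$ and $f\in\hh$, then
\begin{equation}\label{link}
\lim_{t\to\infty}e^{it(H'-E)}W(f_t)\Psi\in\HH_\Psi:=\mathcal U^*\Ob(\mathcal U\Psi\otimes\FF).
\end{equation}
To see this we may assume $f\in\hh_0$. Conjugation by $e^{iq\cdot A}$ changes $W(f_t)$ by a phase which tends strongly to $1$. By Cook's argument for $\Hf+A^2/2m$, the Weyl operators $e^{it\Hf}\mathcal VW(f_t)\mathcal V^*e^{-it\Hf}$ converge strongly, so their test functions converge in $\hh$. This gives (\ref{link}).

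Let $\mathcal D=D(H')\cap D(q^2)\cap D(N^{1/2})$, a subspace of $D(K+\Hf)$. By the Heisenberg equations for $q$ and $a$ it is invariant under the dynamics, and the corresponding norms grow at most polynomially. It suffices to treat unit vectors $\psi\in\varphi(H')\mathcal D\subset\mathcal D$ with $\varphi\in C_c^\infty((-\infty,0))$. States with energy below the ionization threshold decay exponentially in $q$, uniformly on compact energy intervals \cite{Gr}. Therefore $\|q^2\psi_t\|$, $\|p\psi_t\|$ and $\|\Hf^{1/2}\psi_t\|$ are bounded in $t$.

We add uncoupled bosons of negative frequency, in their vacuum state, and put $v=0$ for $\omega<0$. The extended Hamiltonian, still called $H'$, has no new eigenvectors. In the Fourier variable $s$, with $a(s)=(2\pi)^{-1/2}\int_\R e^{i\omega s}a(\omega)d\omega$, free bosons move to the right with unit speed. Since $v\sim\omega^{3/2}$ at zero, its transform satisfies $|\check v|+|\check v'|\le C\langle s\rangle^{-5/2}$. The field equation reads
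\begin{equation}\label{field}
e^{itH'}a(s)\psi_t=a(s-t)\psi+\eta_t(s),\qquad\eta_t(s)=-i\int_0^t\check v(s-t+u)\,e^{iuH'}q\psi_u\,du .
\end{equation}
Hence $\eta_t(s)$ and $\partial_s\eta_t(s)$ are uniformly bounded. Let $N_I$ be the number of bosons with $s\in I$.

\begin{lemma}\label{buffer}
For $\ell\ge R\ge1$ we have $\LIM_t(\psi_t,(N_{(-\infty,-R)}+N_{(R,\ell)})\psi_t)\le CR^{-2}$, with $C$ independent of $\ell$.
\end{lemma}

\begin{proof}
The term $a(s-t)\psi$ tends to zero in $L^2(s<\ell)$. For $s<0$ we have $\|\eta_t(s)\|\le C|s|^{-3/2}$, which settles the first interval. For the second, note that for $T\geq1$
\[
\int\|\eta_T(s)\|^2ds\le C\eps^3T+C/\eps .
\]
Here the frequencies $\omega<\eps$ are estimated by Plancherel's theorem in $u$, and the others by the field energy at times $0$ and $T$. So the integral is $o(T)$. For $s>0$ and $t\le T$ we have $\|\eta_t(s)-\eta_T(s+T-t)\|\le Cs^{-3/2}$. Hence
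\[
\frac1T\int_0^T\!\!\int_R^\ell\|\eta_t(s)\|^2ds\,dt\le CR^{-2}+\frac{2\ell}T\,o(T).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{below}]
Write the Hilbert space as the tensor product of an inner factor, for the particle and the bosons in $s<\ell$, and the outer Fock space over $s>\ell$. For any vector $\Psi$ let $\Psi^\ell$ be its component without outer bosons, regarded as an inner vector. Let $\chi_t^\ell(\Psi)=(\Psi^\ell,\psi_t)$ be the partial inner product, an outer vector. Choose a translation invariant mean $\LIM_\ell$ on the space of all bounded functions on $\R_+$, and define an operator $\rho\ge0$ by
\[
(\Psi,\rho\Psi)=\LIM_\ell\LIM_t\|\chi_t^\ell(\Psi)\|^2 .
\]

We first show that $\tr\rho=1$. Clearly $\tr\rho\le1$. By the bounds on $\eta_t$ and $\partial_s\eta_t$, the mean number of bosons in $(-R,R)$ is finite, and the mean number in all but the first $n$ Neumann modes of this interval is $O(n^{-2})$. Combine this with Lemma \ref{buffer} and the bounds on $q$ and $p$. For every $\eps$ we obtain a finite rank projection $P$, onto states without bosons outside some interval $(-R,R)$, such that $\tr\rho P\ge1-\eps$. The same bounds give $\tr\rho\,(N+|q|^4)<\infty$.

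Next we move the cut with the bosons. Let $\Psi$ lie in $\mathcal D$, or in its algebraic tensor product with finite particle vectors of bounded negative frequencies. For fixed $t$, let $\tilde\Psi$, $\tilde\psi$ and $\tilde q$ denote $\Psi_u$, $\psi_{t+u}$ and $q$ in the interaction picture at time $u$ with respect to $K+\Hf$. The interaction is then $\tilde q\cdot\Phi(\check v(\cdot+u))$. In the derivative of $(\tilde\Psi^\ell,\tilde\psi)$ the inner part of the interaction cancels. With $v^>(s)=\check v(s+u)1(s>\ell)$ there remains
\[
\frac d{du}(\tilde\Psi^\ell,\tilde\psi)=-i\big(\tilde q\tilde\Psi^\ell,\Phi(v^>)\tilde\psi\big)+i\big((a(v^>)\tilde\Psi)^\ell,\tilde q\tilde\psi\big).
\]
By (\ref{field}), $\|\Phi(v^>)\tilde\psi\|\le C(\|v^>\|_1+\|v^>\|_2)\le C(\ell+u)^{-3/2}$. Therefore
\begin{equation}\label{cut}
\big\|e^{i\tau\Hf}\chi^{\ell+\tau}_{t+\tau}(\Psi_\tau)-\chi^\ell_t(\Psi)\big\|\le C\ell^{-1/2}\sup_{0\le u\le\tau}\big(\|q\Psi_u\|+\|N^{1/2}\Psi_u\|\big).
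\end{equation}

Taking the means at fixed $\tau$ shows that $\rho$ commutes with $e^{-i\tau H'}$. Since $\rho$ has finite trace, it is a mixture of orthonormal eigenvectors $\Psi_j$ of $H'$. They lie in $\mathcal D$ because $\tr\rho\,(N+|q|^4)<\infty$. For $\Psi=\Psi_j$ the bound (\ref{cut}) is uniform in $\tau$. For any outer vector $\chi$,
\[
\big(\chi,e^{i\tau\Hf}\chi^{\ell+\tau}_{t+\tau}(\Psi_\tau)\big)=\big(e^{i\tau H'}\big((\Psi_\tau)^{\ell+\tau}\otimes e^{-i\tau\Hf}\chi\big),\psi_t\big).
\]
If $\chi=W(f)\Omega_0$, the first vector on the right is $e^{i\tau(H'-E)}W(f_\tau)\Psi+o(1)$. By (\ref{link}) it converges to a vector in the tensor product of $\HH_\Psi$ with the auxiliary Fock space. By linearity and density this holds for all $\chi$, with a limit of norm at most $\|\chi\|$. Let $P_j$ project onto $\HH_{\Psi_j}$. We conclude that $\|\chi^\ell_t(\Psi_j)\|\le\|P_j\psi\|+C_j\ell^{-1/2}$, and so
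\[
1=\sum_j(\Psi_j,\rho\Psi_j)\le\sum_j\|P_j\psi\|^2 .
\]
The $P_j$ are mutually orthogonal. Hence $\mathcal U\psi\in\Ran\Ob$.
\end{proof}

\section{The infrared divergent channel and the threshold}

We return to the representation (\ref{H}). By Theorem \ref{below} the inequality (\ref{HK}) is now available.

\begin{theorem}\label{far}
Every vector in $\KK$ is localized.
\end{theorem}

On the phase space of the particle put
\[
w=(p^2+2Z/r)^{1/2},\qquad y=\frac{2Z}{rw^2}\in(0,1],\qquad\sigma=\frac{q\cdot p}{rw}\in[-1,1].
\]
A dot denotes the derivative along the classical flow of $h$. Direct computation gives
\begin{equation}\label{flow}
h=w^2\big(\tfrac12-y\big),\quad\dot r=\sigma w,\quad(r/w)\dot{}=(1+y)\sigma,\quad\dot\sigma\ge\frac wr\big(1-\tfrac32y-\sigma^2\big),
\end{equation}
and $|\dot\sigma|\le Cw/r$.

We use the Weyl quantization $\Op$ and H\"ormander's classes $S(\mu)$ for the metric $r^{-2}dq^2+w^{-2}dp^2$. They are defined by $|\partial_q^\alpha\partial_p^\beta a|\le C_{\alpha\beta}\,\mu\,r^{-|\alpha|}w^{-|\beta|}$. The metric is slowly varying and temperate, uniformly in large $R_0$, and its Planck function is $(rw)^{-1}\le(2Zr)^{-1/2}$. We need the composition formula, $L^2$ boundedness, the associated Sobolev spaces, and the sharp G{\aa}rding and Fefferman--Phong inequalities; see \cite[Chapter 2]{Le}.

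Fix a smooth non-decreasing $F$ with $F=0$ on $(-\infty,1]$ and $F=1$ on $[2,\infty)$. Define
\begin{gather*}
a_R=F(r/R)\,F(40\sigma+3),\qquad z=\big(K_0\,w\,r^{-1}\log r\big)^{1/2}F(20y-10),\\
Y=\Op(z)^2,\qquad S_\tau=e^{-i\tau(h-iY)} .
\end{gather*}
The symbol $a_R$ selects distant particles which are not clearly incoming. The bounded operator $Y\ge0$ absorbs particles near the turning point of an ellipse: on the support of $z$ we have $y\ge0.55$, so that $w\sim r^{-1/2}$ and $h\le-c/r$. The $S_\tau$ are contractions.

\begin{lemma}\label{prop}
If $K_0$ and $R_0$ are large enough, then for $R\ge R_0$ and $\tau\geq0$
\begin{equation}\label{decay}
\|r^{-11}S_\tau\Op(a_R)\|\le C\,(R+\tau^{2/3})^{-10}.
\end{equation}
Moreover, for every $\chi\in\Op(a_R)\HH$,
\begin{equation}\label{end}
\liminf_{\tau\to\infty}\|\Pi\,e^{i\tau H}U_\tau\kappa S_\tau\chi\|=0 .
\end{equation}
\end{lemma}

\begin{proof}
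Choose a smooth non-increasing $n(\sigma)\ge-1$ with $n(-1/20)=0$ and $n(-1/10)>10$, such that $n'<0$ on $[-1/10,1/10]$ and $n'=0$ outside $[-1/5,1/5]$. For $k\in\{0,10\}$ let $\mu_k=r^{n(\sigma)-k}$. Then
\[
\dot\mu_k/\mu_k=(n(\sigma)-k)\,\sigma\,w/r+n'(\sigma)\,\dot\sigma\log r .
\]
We claim that $\dot\mu_k/\mu_k-z^2\le-cw/r$ everywhere. For $y\ge0.6$ this holds if $K_0$ is large. For $y\le0.6$, (\ref{flow}) gives $\dot\sigma\ge0.06\,w/r$ on the support of $n'$, so the second term is non-positive. If $|\sigma|\ge1/10$ the first term is at most $-cw/r$. If $|\sigma|\le1/10$ the second term dominates the first once $R_0$ is large.

Derivatives of $\mu_k$ lose powers of $\log r$. For this step we therefore multiply the metric by $r^{1/10}$. The new metric is admissible, its Planck function is at most $Cr^{-2/5}$, and $\mu_k$ is an admissible weight for it. The symbols $\dot\mu_k/\mu_k$ and $z^2$ have weight $r^{1/20}w/r$. Let $u_k=\Op(\mu_k)S_\tau\Op(a_R)u$, where $u$ is a Schwartz function of norm one; $S_\tau$ preserves Schwartz space. On each of the finitely many Sobolev spaces involved, $\Op(\mu_k^{-1})\Op(\mu_k)=1+O(R_0^{-1/4})$. So remainders can be estimated in terms of $u_k$, and the composition formula gives
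\[
\tfrac12\frac d{d\tau}\|u_k\|^2=\big(u_k,\Op(\dot\mu_k/\mu_k-z^2)u_k\big)+O(R_0^{-1/4})\,\|\Op(\sqrt{w/r})u_k\|^2 .
\]
The error in the sharp G{\aa}rding inequality has the same form. Since $w/r\ge cr^{-3/2}$, for large $R_0$ we get
\[
\frac d{d\tau}\|u_k\|^2\le-c\,\|r^{-3/4}u_k\|^2 .
\]
At $\tau=0$ we have $\|u_k\|\le CR^{-k}$, because $n\le0$ and $r\ge R$ on the support of $a_R$. Hence $\|r^{10}u_{10}\|\le C\|u_0\|\le C$ for all $\tau$. By H\"older's inequality, $x=\|u_{10}\|^2$ satisfies $x'\le-cx^{43/40}$. Thus $x^{-3/40}\ge c(R^{3/2}+\tau)$. Since $\mu_{10}\ge r^{-11}$, this proves (\ref{decay}).

For (\ref{end}) we split $S_\tau\chi$ according to the spectrum of $h$. By (\ref{decay}), $S_\tau\chi$ tends to zero after multiplication by any compact particle operator. This disposes of $1(h<-\eps)$, which has finite rank. Also $\|\kappa1(h>1/\eps)\|\le C\eps$.

Next, $\int_0^\infty\|\Op(z)S_\tau\chi'\|^2d\tau\le\frac12\|\chi'\|^2$ for every $\chi'$. The operator $\Op(z)$ is $h$-smooth on $[\eps,1/\eps]$, since $\Op(z)r^{2/3}$ is bounded. So $e^{i\tau h}1(\eps\le h\le1/\eps)S_\tau\chi$ converges. By Lemma \ref{exist} this part contributes nothing to (\ref{end}).

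The threshold part remains. If $(h+iY)u=0$, then $Yu=0$ and $S_\tau^*u=u$, so that $(u,\chi)=(u,S_\tau\chi)\to0$. Thus $\chi$ lies in the closure of the range of $h-iY$. Write $\chi=(h-iY)\chi'+\chi''$ with $\|\chi''\|\le\delta$. Then
\[
\|1(|h|\le\eps)S_\tau\chi\|\le\delta+\eps\|\chi'\|+\|YS_\tau\chi'\| ,
\]
and the last term is square integrable in $\tau$. Let $\tau\to\infty$ along a suitable sequence, then $\eps\to0$, then $\delta\to0$.
\end{proof}

We must show that what $Y$ absorbs is almost orthogonal to $\KK$. To this end we subtract from $H$ the energy of the radiation which has left the particle.

\begin{lemma}\label{local}
For $\tau\ge4$ there is a closed form $H_\tau$ on $\KK$, with domain $\KK\cap\QQ$ and $H_\tau\ge\tau^{-2}H\ge0$, which has the following property. Let $\psi\in\mathcal D_0$, $t\ge0$, let $X$ be a bounded particle operator, and put $\chi=U_\tau\kappa X\kappa\psi_t$. Then for $\xi\in\KK\cap\QQ$
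\[
\big|H_\tau(\xi,\Pi\chi)-\big(\xi,(\tfrac12p^2+V)\chi\big)\big|\le C_{\psi,\kappa}\|X\|\big(\tau^{-1}\|\xi\|+\tau^{-2}\|\xi\|_\QQ\big).
\]
\end{lemma}

\begin{proof}
{\it Localization of the field energy.} Consider the real field
\[
J(s)=(2\pi)^{-1/2}\int_0^\infty\omega^{1/2}\big(e^{i\omega s}a(\omega)+e^{-i\omega s}a^*(\omega)\big)d\omega .
\]
For a real function $j$ with $j'\in C_c^\infty(\R)$, let $B_j(\nu)$, $\nu>0$, be the Fourier transform of $jJ$. If $\mathsf P$ is the projection onto positive frequencies, then
\[
B_j=\mathsf Pj\mathsf P\,\omega^{1/2}a+\mathsf Pj\mathsf P^\perp\omega^{1/2}a^* .
\]
The coefficient of $a^*$ has the kernel $(2\pi)^{-1/2}\hat\jmath(\nu+\omega)\omega^{1/2}$, with squared Hilbert--Schmidt norm $\|j'\|^2/8\pi$. So $B_j$ is bounded from $\QQ$ to $L^2(\R_+;\HH^3)$. Put $\EE_j(\xi,\chi)=(B_j\xi,B_j\chi)$.

We bring $\EE_j$ into normal order. Transposition in the variable $s$ exchanges $\mathsf P$ and $\mathsf P^\perp$. Apart from the factors $\omega^{1/2}$, the coefficient of $a^*a$ is therefore $\mathsf Pj\mathsf Pj\mathsf P+\mathsf Pj\mathsf P^\perp j\mathsf P=\mathsf Pj^2\mathsf P$. The coefficient of $a^*a^*$ is the symmetrization $\frac12\mathsf Pj^2\mathsf P^\perp$ of $\mathsf Pj\mathsf Pj\mathsf P^\perp$. The constant is $3\|j'\|^2/8\pi$. Hence, if $j_1^2+j_2^2=1$,
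\begin{equation}\label{IMS}
\EE_{j_1}+\EE_{j_2}=\Hf+c_*,\qquad c_*=\tfrac3{8\pi}\big(\|j_1'\|^2+\|j_2'\|^2\big).
\end{equation}
To justify the computation, replace $a$ by $P_na$ and let $n\to\infty$. This uses only the CCR and $\omega^{1/2}a(\omega)\chi\in L^2$. So (\ref{IMS}) also holds for the forms $\EE^+_j$ and $\EE^b_j$ built from $a^+$ and $b$, with $\Hf^+$ and $\Hr$ in place of $\Hf$.

Take $j_1,j_2$ to be fixed functions of $s/\tau$, with $j_1$ supported in $s\le\tau/2$ and $j_2$ in $s\ge\tau/4$. Then $c_*=O(1/\tau)$. On $\KK\cap\QQ$ define
\[
H_\tau=(1+\tau^{-2})H-\EE^+_{j_2}+c_* .
\]
By (\ref{HK}) and (\ref{IMS}), $\tau^{-2}H\le H_\tau\le2H+c_*$, so the form is closed. The projection $\Pi$ commutes with $H$ and with the outgoing field, and $\|\chi\|_\QQ\le C\|X\|$. By (\ref{b}) it therefore suffices to estimate $(\Hr-\EE^+_{j_2}+c_*)(\xi,\chi)$.

{\it Transport to time zero.} Let $\check\gamma$ be the Fourier transform of the even function $\gamma$, which is a Schwartz function. By (\ref{b}) the field built from $b$ is $J(s)-p\check\gamma(s)$. Under the dynamics of $H$,
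\[
(\partial_t+\partial_s)J=p\,\check\gamma'(s).
\]
Integrating along characteristics, for $\chi'\in\QQ$ and real $u$,
\begin{equation}\label{transport}
\big\|e^{i\nu u}e^{iuH}B_{j(\cdot-u)}e^{-iuH}\chi'-B_j\chi'\big\|\le C\|\chi'\|_\QQ\Big|\int_0^u\|j(\cdot-u')\check\gamma'\|\,du'\Big| .
\end{equation}
By (\ref{apm}) the first term converges weakly to $B_j^+\chi'$ as $u\to\infty$.

Write $\approx$ for equality up to $C\tau^{-2}\|X\|\|\xi\|_\QQ$. Since $j_2$ is supported in $s\ge\tau/4$, we have $\EE^+_{j_2}\approx\EE_{j_2}\approx\EE^b_{j_2}$ on $(\xi,\chi)$. The field $b$ evolves freely under $U_\tau$, and $U_\tau$ is uniformly bounded on $\QQ$. With $j=j_1(\cdot+\tau)$, which is supported in $s\le-\tau/2$, we obtain
\begin{align*}
(\Hr-\EE^+_{j_2}+c_*)(\xi,\chi)&\approx\EE^b_{j_1}(\xi,\chi)=\EE^b_j(U_\tau^*\xi,\kappa X\kappa\psi_t)\\
&\approx\EE_j(\kappa X^*\kappa U_\tau^*\xi,\psi_t)\approx\EE_{j(\cdot+t)}(e^{itH}\kappa X^*\kappa U_\tau^*\xi,\psi).
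\end{align*}
The last step is (\ref{transport}) with $u=-t$, and its error is uniform in $t$.

Finally apply the normal ordered form of $\EE_{j(\cdot+t)}$ to $\psi\in\mathcal D_0$. The constant is $O(1/\tau)$. By scaling, the kernel $(\omega\omega')^{1/2}\widehat{j^2}(\omega+\omega')$ of the pair terms has Hilbert--Schmidt norm $O(1/\tau)$, and the translation by $t$ changes only its phase. The term $a^*a$ decays rapidly in $\tau$, because the one-boson functions in $\psi$, multiplied by $\omega^{1/2}$, are Schwartz functions of $s$. So the last expression is at most $C\tau^{-1}\|X\|\|\xi\|$.
\end{proof}

\begin{lemma}\label{neg}
Let $z_\Lambda$, $\Lambda\ge2$, be a bounded family in $S(1)$, supported in $\{\Lambda\le r\le4\Lambda,\ y\ge0.55\}$. For $\psi\in\mathcal D_0$, $t,\tau\ge0$ and bounded particle operators $X$,
\[
\|\Pi\,U_\tau\kappa\Op(z_\Lambda)X\kappa\psi_t\|\le C\Big(\frac\Lambda{\Lambda+\tau}+\frac{\log(2+\tau)}{\Lambda^{1/2}}\Big)\|(1+r/\Lambda)^{-11}X\| .
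\]
\end{lemma}

\begin{proof}
Normalize the last norm to $1$. For $s\ge0$ put $X_s=\Op(e^{sh}z_\Lambda)X$, where $e^{sh}$ is the exponential of the symbol. On the support of $z_\Lambda$ we have $-C/\Lambda\le h\le-c/\Lambda$, and the Planck function is of order $\Lambda^{-1/2}$. The calculus gives, with a smaller $c>0$,
\[
\|X_s\|+\Lambda^2\|r^{-2}X_s\|+\Lambda^{3/2}\|\partial_sX_s-hX_s\|\le Ce^{-cs/\Lambda}.
\]
In particular the claim is trivial for $\tau\le4$. For $\tau\ge4$ take a unit vector $\xi\in\KK$, and set $\xi(s)=e^{-sH_\tau}\xi$ and $\chi(s)=U_\tau\kappa X_s\kappa\psi_t$. Since $H_\tau\ge\tau^{-2}H\geq 0$, we have $\|\xi(s)\|\le1$ and $\|\xi(s)\|_\QQ\le C(1+\tau s^{-1/2})$. Now
\[
\frac d{ds}(\xi(s),\chi(s))=-H_\tau(\xi(s),\Pi\chi(s))+(\xi(s),\partial_s\chi(s)).
\]
By Lemma \ref{local} we may replace $H_\tau$ by $\frac12p^2+V$. By Lemmas \ref{cook} and \ref{noise} we may move this operator through $U_\tau\kappa$, where it becomes $h$. It then cancels the second term to leading order. Altogether the derivative is bounded by
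\[
Ce^{-cs/\Lambda}\big(\tau^{-1}(1+s^{-1/2})+\Lambda^{-2}\log\tau+\Lambda^{-3/2}\big).
\]
As $\chi(s)\to0$, integration over $s$ bounds $\|\Pi\chi(0)\|$ by $C(\Lambda/\tau+\Lambda^{-1/2}\log\tau)$. Combine this with $\|\chi(0)\|\le C$.
\end{proof}

\begin{lemma}\label{out}
For $\xi\in\KK$ we have $\sup_{t\ge0}|(\xi_t,\Op(a_R)\xi_t)|\to0$ as $R\to\infty$.
\end{lemma}

\begin{proof}
The operators $\Op(a_R)$ are uniformly bounded, and $\sup_t\|(1-\kappa)\xi_t\|\to0$ as $\kappa\to1$. So it suffices to show that
\begin{equation}\label{goal}
\sup_{t\ge0}\|\Pi\,\kappa\Op(a_R)\kappa\psi_t\|\to0\qquad\text{for }\psi\in\mathcal D_0 .
\end{equation}
Put $X_\tau=S_\tau\Op(a_R)$ and $R_\tau=R+\tau^{2/3}$. Then
\[
\frac d{d\tau}\,e^{i\tau H}U_\tau\kappa X_\tau\kappa\psi_t=e^{i\tau H}\big(i(VU_\tau\kappa-U_\tau\kappa V_0)-U_\tau\kappa Y\big)X_\tau\kappa\psi_t .
\]
Apply $\Pi$ and integrate over $\tau\geq0$. By (\ref{end}) there is no contribution from $\tau=\infty$.

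The first order term in the Weyl product of $z$ with itself vanishes. With a dyadic partition of unity in $r$ we can therefore write
\[
Y=\sum_\Lambda\Lambda^{-3/2}\log\Lambda\;\Op(z_\Lambda)+Y',
\]
where $z_\Lambda$ is as in Lemma \ref{neg} and $Y'r^2$ is bounded. By Lemmas \ref{cook} and \ref{noise}, and interpolation in (\ref{decay}), the potential term and $Y'$ contribute at most
\[
C\int_0^\infty\log(2+\tau)\,\|r^{-2}X_\tau\|\,d\tau\le C\int_0^\infty\log(2+\tau)\,R_\tau^{-20/11}d\tau .
\]
This tends to zero as $R\to\infty$, because $\frac23\cdot\frac{20}{11}>1$. By Lemma \ref{neg} and (\ref{decay}), the term with index $\Lambda$ contributes at most
\[
C\,\frac{\log\Lambda}{\Lambda^{3/2}}\int_0^\infty\Big(\frac\Lambda{\Lambda+\tau}+\frac{\log(2+\tau)}{\Lambda^{1/2}}\Big)\min\big(1,\Lambda^{11}R_\tau^{-10}\big)\,d\tau .
\]
The minimum cuts off the integral at $\tau=\Lambda^{33/20}$. So this is at most $C\Lambda^{-1/4}$ uniformly in $R$, and it tends to zero for fixed $\Lambda$ as $R\to\infty$. Summation over dyadic $\Lambda$ gives (\ref{goal}).
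\end{proof}

It remains to show that a distant particle cannot be incoming all the time.

\begin{proof}[Proof of Theorem \ref{far}]
Let $\psi\in\mathcal D_0$ and write $\langle X\rangle_T=T^{-1}\int_0^T(\psi_t,X\psi_t)dt$. For $T$ large compared with $R$ put
\[
d=\frac rw\,F(r/2R)\big(1-F(r/T^{3/2})\big)\ge0 .
\]
By the Fefferman--Phong inequality $\Op(d)\ge-CT^{3/4}$, and $(\psi,\Op(d)\psi)$ is bounded in $T$. Hence
\begin{equation}\label{lower}
\liminf_{T\to\infty}\langle i[H,\Op(d)]\rangle_T\ge0 .
\end{equation}
We bound the commutator from above, writing $H=h+(V-V_0)+\Hr$.

By (\ref{flow}), $\dot d\le-\frac1{40}F(r/2R)$ where $\sigma\le-1/40$ and $r\le T^{3/2}$. Where $\sigma\ge-1/40$ we have $a_R=1$ on the support of $d$. Since $\dot d$ is bounded in $S(1)$ and all these symbols vanish for $r\le R$, the sharp G{\aa}rding inequality gives
\[
i[h,\Op(d)]\le-\tfrac1{40}F(r/2R)+C\Op(a_R)+CF(2r/T^{3/2})+CR^{-1/2}.
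\]
The average of the third term tends to zero, because $\|q\psi_t\|\le C_\psi(1+t)$. The contribution of $V-V_0$ is $O(R^{-1/2})$, because $r^2(V-V_0)$ is $H$-bounded and $\|r^{-2}\Op(d)\|\le CR^{-1/2}$.

Finally, $i[\Hr,\Op(d)]$ is the symmetrized product of $\Op(\nabla_qd)$ and $G(0)p-\phi$. Decompose $\Op(\nabla_qd)$ into pieces $D_\Lambda$ with symbols supported in $\Lambda\le r\le4\Lambda$, where $\Lambda$ is dyadic and $R/2\le\Lambda\le2T^{3/2}$. The symbols are bounded in $S(1/w)$, so that
\[
\|D_\Lambda\|\le C\Lambda^{1/2},\qquad\|[H,D_\Lambda]\psi_t\|\le C_\psi\Lambda^{-1/2}.
\]
Let $\zeta=\Lambda^{-1}\int_0^\Lambda\theta_\tau\,d\tau$. By (\ref{U}),
\[
G(0)p-\phi=i[H,\zeta]-\Lambda^{-1}\big(\theta_\Lambda-c(\Lambda)p\big).
\]
Integrating by parts in $t$ and using Lemma \ref{noise}, we get
\[
|\langle D_\Lambda\cdot(G(0)p-\phi)\rangle_T|\le C_\psi\log\Lambda\,\big(\Lambda^{1/2}T^{-1}+\Lambda^{-1/2}\big).
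\]
The sum over $\Lambda$ is at most $C_\psi(T^{-1/4}\log T+R^{-1/4})$. With (\ref{lower}) we arrive at
\[
\limsup_{T\to\infty}\langle F(r/2R)\rangle_T\le C\sup_{t\geq0}|(\psi_t,\Op(a_R)\psi_t)|+C_\psi R^{-1/4},
\]
where $C$ does not depend on $\psi$. Given $\xi\in\KK$, take $\psi$ close to $\xi$ and let $R\to\infty$. Lemma \ref{out} shows that $\xi$ is localized.
\end{proof}

\section{Absence of localized states above the ground state}

\begin{theorem}\label{relax}
If $\xi$ is a localized unit vector of bounded energy, then
\[
(\xi,H\xi)-\Hf^+(\xi,\xi)\le E_0 .
\]
\end{theorem}

The mean state $\varpi(B)=\LIM_t(\xi_t,B\xi_t)$ is stationary and contains neither incoming nor outgoing radiation. We show that its energy cannot be lowered by any operation on the particle and finitely many modes. We then apply this to the operation which replaces them by an approximate ground state.

Let $\xi=1_E\xi$, where $1_E=1(H\le E)$. Let $\mathfrak A$ be the $*$-algebra of operators $B$ on $\bigcap_nD(H^n)$ such that, for some $k$ and all $n$, $B$ and $B^*$ are bounded from $D(H^{n+k})$ to $D(H^n)$. For a Schwartz function $\varphi$ put $X[\varphi]=\int\varphi(t)X(t)dt$. Commutators with $H$ differentiate $\varphi$, so the components of $p[\varphi]$ and $\phi[\varphi]$ belong to $\mathfrak A$. So do $a^\pm(f)$ for $f\in\hh_0$.

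Let $\hat B$ be the class of $B$ in the Hilbert space obtained from the inner product $\varpi(B'^*B)$ on $\mathfrak A$. Since $\|\hat B\|\le\|B1_E\|$, it is also defined for $B$ in the norm closure of $\mathfrak A1_E$. The formula $e^{iuL}\hat B=\widehat{B(u)}$ defines a strongly continuous unitary group. We call $B$ {\it raising} if $\hat B\in\Ran1(L\ge0)$. A {\it word} is a product of components of $p[\varphi_i]$ and $\phi[\varphi_i]$, followed on the right by a bounded function of $H$.

\begin{lemma}\label{words}
Every word is raising.
\end{lemma}

\begin{proof}
Let $\mathfrak L$ be the span of the $a^\pm(f)$, $f\in\hh_0$, and their adjoints. It coincides with the span of the components of $p[\varphi]$ and $\phi[\varphi]$ with $\hat\varphi\in C_c^\infty(\R\setminus\{0\})$. Indeed, $a^+(f)-a^-(f)=i\int_\R(f_u,g)\cdot p(u)du$ and $g$ has no zeros, which accounts for $p[\varphi]$. Moreover (\ref{apm}) remains valid with $g$ in place of a component of $f$, since $(g_u,g)=O(u^{-2})$. After smearing with $\varphi$ it expresses $\phi[\varphi]$ as an outgoing field plus some $p[\tilde\varphi]$ of the same kind, and every outgoing field arises in this way.

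By Lemma \ref{energy} and the Riemann--Lebesgue lemma, $\|a^\pm(f)\chi_t\|\to0$ for all $\chi\in\QQ$. So $a^\pm(f)$ times a bounded function of $H$ has class zero.

We use induction on the length of the word. Length zero is trivial. By continuity we may assume that the test functions in the word $B$ to which a factor is added have compact support. Let $B$ be such a word, and suppose it is raising. Then $a^\pm(f)^*B$ is raising. We claim that $a^\pm(f)B$ is raising too.

Let $X$ be a component of $p$ or $\phi$. The commutator $[a(f_t),X]$ is zero or a component of $(f_t,g)$. So (\ref{apm}) gives, as forms,
\[
[a^+(f),X[\varphi]]=\int_\R(f_u,g)\cdot\Big(c_X\varphi(u)+i\int_{-\infty}^u\varphi(t)\,[p(u),X(t)]\,dt\Big)du
\]
with a constant vector $c_X$. The expression in brackets is a form on $\QQ$, bounded uniformly in $u$, and it vanishes to the left of the support of $\varphi$. Now commute $a^+(f)$ to the right end of $B$. For $B'\in\mathfrak A$ we obtain
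\[
\varpi\big(B'^*a^+(f)B\big)=\int_\R(f_u,g)\cdot\beta(u)\,du ,
\]
where $\beta$ is bounded, independent of $f$, and supported in a half-line. Suppose that $\hat B'$ has $L$-spectrum in $(-\infty,-\eps]$. Then the left side vanishes for $f$ supported in $(0,\eps)$. Hence the Fourier transform of $\beta$ vanishes on an interval. It is the boundary value of a function analytic in a half-plane, so $\beta=0$. The left side therefore vanishes for all $f$. Such $\hat B'$, with $\eps>0$ arbitrary, are dense in $\Ran1(L<0)$. This proves the claim for $a^+$, and $a^-$ is treated in the same way.

Thus every element of $\mathfrak LB$ is raising. Any Schwartz function $\varphi$ is the sum of a function with Fourier support in $(-\eps,\eps)$ and a limit of functions with $\hat\varphi\in C_c^\infty(\R\setminus\{0\})$. So the class of $X[\varphi]B$ has $L$-spectrum in $[-\eps,\infty)$ for every $\eps>0$. This completes the induction.
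\end{proof}

\begin{lemma}\label{compact}
If $B$ is a compact operator on $\HH_n=L^2(\R^3)\otimes\FF(P_n\hh)$, then $(B\otimes1)1_E$ is raising.
\end{lemma}

\begin{proof}
Let $\WW$ be the norm closed span of the words multiplied on the right by $1_E$. Its elements are raising, and $1_E\in\WW$. The bounded operators $X$ with $X\WW\subset\WW$ form a norm closed algebra $\mathfrak M$. It suffices to show that $B\otimes1\in\mathfrak M$.

Clearly $e^{itH}\in\mathfrak M$, and it acts continuously on $\WW$. Hence $\mathfrak M$ contains the smooth compactly supported functions of $H$. So the set $\WW_0$ of elements of $\WW$ whose range has bounded energy is dense in $\WW$.

Let $X$ be $x\cdot p$ with $x\in\R^3$, or $a(f)+a^*(f)$ with $f\in\hh_0$. Take a real $\varphi$ with $\hat\varphi\in C_c^\infty$. By (\ref{apm}) and the description of $\mathfrak L$, $X[\varphi]$ is a combination of words of length one, and it preserves $\WW_0$. It changes the energy by a bounded amount, so $\|X[\varphi]^k1_{E'}\|\le C^k\sqrt{k!}$. The exponential series shows that $e^{iX[\varphi]}\in\mathfrak M$. As $\varphi\to\delta$, $X[\varphi]\to X$ in norm from $D(H)$ to $\HH$, because $X$ maps $D(H)$ to $\QQ$. Since $e^{isX}$ is bounded on $D(H)$, Duhamel's formula gives $e^{iX}\in\mathfrak M$. By continuity and integration, $\mathfrak M$ contains all $\kappa(p)$, and all integrals of $W(f)$ against integrable functions on $P_n\hh$. The latter are dense in the compact operators on $\FF(P_n\hh)$.

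Let $u_x=V(\cdot+x)-V$, which belongs to $L^2(\R^3)$ by (P). For $B'\in\WW_0$,
\[
He^{-ix\cdot p}B'=e^{-ix\cdot p}(H+u_x)B' .
\]
Approximating $u_x$ in $L^2$ by test functions, we see that the right side is a norm limit of operators whose ranges have bounded energy. So the left side is the norm limit of its versions with $H$ cut off, and it lies in $\WW$. Hence $u_xB'\in\WW$. Thus the compact self-adjoint particle operators $\kappa u_x\kappa$ belong to $\mathfrak M$.

Together with the translations they act irreducibly on $L^2(\R^3)$. Indeed, an operator commuting with all of them is a function of $p$ for which almost every point of $\{\hat V\ne0\}$ is a period, and such a function is constant. An irreducible $C^*$-algebra containing a non-zero compact operator contains all compact operators. So $\mathfrak M$ contains all compact particle operators, and the lemma follows by taking products.
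\end{proof}

\begin{proof}[Proof of Theorem \ref{relax}]
Given $\eps>0$, choose $k$ and a unit vector $\Psi\in\HH_k\cap D(H)$ with $(\Psi,H\Psi)\le E_0+\eps$. For $n\ge k$ take an orthonormal basis $e_i\in D(H)$ of $\HH_n$ and put $B_i=|\Psi\rangle\langle e_i|\otimes1$. These operators are bounded on $\QQ$. Since $L$ acts as the commutator with $H$, Lemma \ref{compact} gives
\[
\varpi\big(B_i^*B_i(H-E_0)\big)\le\varpi\big(B_i^*(H-E_0)B_i\big).
\]
As $\xi$ is localized and has bounded energy, the restriction of $\varpi$ to the operators on $\HH_n$ is given by a density matrix. Hence the left sides add up to $(\xi,H\xi)-E_0$. The right sides add up to at most the value of $\varpi$ on the partial expectation of $H-E_0$ in $\Psi$. Computing this partial expectation, we find
\begin{equation}\label{reset}
(\xi,H\xi)\le(\Psi,H\Psi)+\varpi\big(d\Gamma(P_n^\perp\omega P_n^\perp)\big)+2\operatorname{Re}\varpi\big(a(P_n^\perp f)\big),
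\end{equation}
where $f(\omega)=\omega(\Psi,a(\omega)\Psi)-g(\omega)(\Psi,p\Psi)$ does not depend on $n$. The last term tends to zero as $n\to\infty$, because $\omega^{-1/2}P_n^\perp f\to0$.

For the middle term we work in $L^2(\R_+;\HH^3)$ and write
\[
\omega^{1/2}e^{itH}a(\omega)\xi_t=e^{-i\omega t}\omega^{1/2}a^+(\omega)\xi+c_t(\omega).
\]
Let $k_+(s)=(2\pi)^{-1/2}\int_0^\infty i\omega\gamma\,e^{i\omega s}d\omega$. This function and its derivative are $O(\langle s\rangle^{-2})$. In the variable $s$ the field equation gives two formulas,
\[
c_t(s)=-\int_0^\infty k_+(s+u)\,p(t+u)\xi\,du=c_0(s-t)+\int_{-t}^0k_+(s+u)\,p(t+u)\xi\,du .
\]
By the first, $\partial_sc_t$ is bounded and $\|c_t(s)\|\le C\langle s\rangle^{-1}$ for $s\ge0$. By the second, the same bound holds for $s\le0$, up to a term which tends to zero in $L^2(s<0)$. Hence, for large $t$, $c_t$ is uniformly close to its image under a fixed finite rank operator on $L^2(\R_+)$. With $Q_n=\omega^{1/2}P_n\omega^{-1/2}$ it follows that $\limsup_t\|(1-Q_n)c_t\|\to0$ as $n\to\infty$. For fixed $n$ we have $Q_ne^{-i\omega t}\omega^{1/2}a^+\xi\to0$ as $t\to\infty$. Therefore
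\[
\varpi\big(d\Gamma(P_n^\perp\omega P_n^\perp)\big)=\LIM_t\|(1-Q_n)\,\omega^{1/2}a\,\xi_t\|^2\longrightarrow\Hf^+(\xi,\xi)\qquad(n\to\infty).
\]
Insert this in (\ref{reset}) and let $\eps\to0$.
\end{proof}

\end{document}
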